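\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools,hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{construction}[definition]{Construction}
\newtheorem{problem}[definition]{Problem}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{claim}[definition]{Claim}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\ii{\mathrm{i}}
\def\eps{\varepsilon}
\def\tri{\triangle}
\def\ce{\coloneqq}
\def\sm{\setminus}
\DeclareMathOperator{\sol}{sol}
\DeclareMathOperator{\sq}{sq}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\vol}{vol}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Maximum number of equilateral triangles, squares,\\ and similar triangles in the plane}
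\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the 1970s, Erd\H{o}s and Purdy asked how many similar copies of a fixed pattern can be determined by $n$ points in the plane.
We prove that the maximum number of equilateral triangles is $\big(\frac13-\frac{\sqrt3}{4\pi}\big)n^2+O(n)$, that the maximum number of squares is $\big(\frac14-\frac1{2\pi}+o(1)\big)n^2$, and that the maximum number of isosceles right triangles is $(0.43306\ldots+o(1))n^2$.
The proofs combine Freiman's theorem with rearrangement inequalities.

We also show that the answer is $n^2/12+O(n)$ for every triangle whose shape lies outside a fixed algebraic set of measure zero. This is the counterpart, for exact similarity, of the theorem of Balogh, Clemen, and Lidick\'y on almost similar triangles.
\end{abstract}

\section{Introduction}\label{sec:intro}
For a finite set $Q\subseteq\R^2$, let $S(n,Q)$ be the maximum number of subsets similar to $Q$ in a set of $n$ points in the plane. The problem of determining $S(n,Q)$ goes back to Erd\H{o}s and Purdy~\cite{EP3,EP4}, see also Chapter~6 in~\cite{BMP}. Trivially, $S(n,Q)=O(n^2)$. Elekes and Erd\H{o}s~\cite{EE} showed that this is the right order for every triangle, and Laczkovich and Ruzsa~\cite{LR} characterized the patterns for which it is the right order. To our knowledge, the coefficient of $n^2$ has not been determined for any non-collinear pattern.

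The most studied case is the equilateral triangle $\tri_{eq}$. \'Abrego and Fern\'andez-Merchant~\cite{AF} proved that
\[
\Big(\frac13-\frac{\sqrt3}{4\pi}\Big)n^2-O(n^{3/2})\le S(n,\tri_{eq})\le \frac{(n-1)^2}{4},
\]
where the lower bound comes from the points of a triangular lattice inside a disc. We show that this construction is optimal up to a linear error term.

\begin{theorem}\label{thm:eq}
We have $S(n,\tri_{eq})=\big(\frac13-\frac{\sqrt3}{4\pi}\big)n^2+O(n)$.
\end{theorem}

Two other classical cases are the square $\square$ and the isosceles right triangle $\tri_{ir}$. For squares, a disc in $\Z^2$ gives $\big(\frac14-\frac1{2\pi}-o(1)\big)n^2$, while the known upper bound is about $n^2/8$, see~\cite{Ku}. For isosceles right triangles, \'Abrego, Fern\'andez-Merchant, and Roberts~\cite{AFR} proved an upper bound of $2n^2/3$, and discovered that a single lattice disc is \emph{not} optimal: it is better to add a small concentric disc from a shifted lattice. We settle both cases asymptotically.

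\begin{theorem}\label{thm:sq}
We have $S(n,\square)=\big(\frac14-\frac1{2\pi}+o(1)\big)n^2$.
\end{theorem}

Let $\varphi(u)$ be the probability that two independent uniform points of the unit disc are at distance at most $\sqrt u$. Let $\kappa_0\ce\frac34-\frac1\pi$, and
\begin{equation}\label{eq:G}
G(x,y)\ce\kappa_0(x^2+y^2)+\frac{x^2}{2}\varphi\Big(\frac{2y}{x}\Big)+\frac{y^2}{2}\varphi\Big(\frac{2x}{y}\Big),
\qquad
\kappa_1\ce\max_{x,y\ge0,\ x+y=1}G(x,y),
\end{equation}
where $G(x,0)=G(0,x)=\kappa_0x^2$. Numerically, $\kappa_1=0.43306\ldots$, which is the constant given by the construction in~\cite{AFR}.

\begin{theorem}\label{thm:ir}
We have $S(n,\tri_{ir})=(\kappa_1+o(1))n^2$.
\end{theorem}

Our last result concerns a typical triangle. B\'ar\'any and F\"uredi~\cite{BF} introduced an approximate version of the problem, in which the angles may be off by a small $\eps$. Balogh, Clemen, and Lidick\'y~\cite{BCL} proved that the answer to this version is $(1/24+o(1))n^3$ for almost all triangles, and Balogh and Luo~\cite{BL} gave a computer-free proof using the Tur\'an density of long tight cycles minus one hyperedge. We solve the original problem, where $\eps=0$, for almost all triangles. For $z\in\C\sm\R$, let $\tri_z$ be the triangle with vertices $0,1,z$.

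\begin{theorem}\label{thm:gen}
There are a constant $C$ and a nonzero real polynomial $F$ in two variables such that, for every $z\in\C\sm\R$ with $F(\mathrm{Re}\,z,\mathrm{Im}\,z)\ne0$ and every $n$, we have
\[
\Big|S(n,\tri_z)-\frac{n^2}{12}\Big|\le Cn.
\]
If only copies with the same orientation are counted, then the same estimate holds for all but finitely many $z\in\C\sm\R$.
\end{theorem}

The lower bound in Theorem~\ref{thm:gen} holds for every triangle, by the following construction.

\begin{construction}\label{con:lines}
Let $(\alpha_1,\alpha_2,\alpha_3)\ce(z-1,-z,1)$. Three distinct points $x_1,x_2,x_3$ are the images of $0,1,z$ under an orientation-preserving similarity if and only if $\alpha_1x_1+\alpha_2x_2+\alpha_3x_3=0$. Let $m\ce\lfloor(n-1)/6\rfloor$, and take the points $k/\alpha_j$, where $k\in\Z$, $|k|\le m$, and $j\in\{1,2,3\}$. These $6m+1$ points lie on three distinct lines through $0$. The nonzero solutions of $k_1+k_2+k_3=0$ give $3m^2+3m\ge n^2/12-n/2$ distinct copies of $\tri_z$.
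\end{construction}

The closest earlier result to Theorem~\ref{thm:gen} is due to Aaronson~\cite{Aa}. He used three arithmetic progressions to show that every three-term linear equation with integer coefficients has $(1/12-o(1))n^2$ solutions in some set of $n$ integers, and he proved that for every $\eps>0$, there is such an equation with at most $(1/12+\eps)n^2$ solutions in every large set.

Let us outline the upper bounds. In a minimal counterexample, every cut is crossed by many copies of the pattern. Starting from the Balog--Szemer\'edi--Gowers theorem and Freiman's theorem, we use this expansion to cover the \emph{whole} point set by boundedly many similar images of one generalized arithmetic progression, see Proposition~\ref{pro:cover}. For the three special patterns, this progression is essentially invariant under a rotation, and hence it is at least two-dimensional. We then compare the count with an integral over the plane. For equilateral triangles, we use a discrete Riesz inequality with an explicit error term, see Proposition~\ref{pro:riesz}. For the other two patterns, divisibility by $1+\ii$ is an additional obstacle, which we overcome by a layer-cake argument for squares and by an induction over residue classes for isosceles right triangles. For a typical triangle there is no invariance, and the count is governed by a Tur\'an-type problem in a $K_4$-free graph.

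We note that Freiman-type theorems were applied to sets with many similar copies by \'Abrego, Elekes, and Fern\'andez-Merchant~\cite{AEF}. Splitting a set into additively structured pieces in order to count solutions is an idea from Green and Sisask~\cite{GS} and Aaronson~\cite{Aa}. Our compressions are in the spirit of Green and Tao~\cite{GT}.

Section~\ref{sec:pre} collects notation and quoted results. In Sections~\ref{sec:riesz} and~\ref{sec:str}, we prove the discrete Riesz inequality and the structure result. Theorem~\ref{thm:eq} is proved in Section~\ref{sec:eq}, Theorems~\ref{thm:sq} and~\ref{thm:ir} in Section~\ref{sec:gauss}, and Theorem~\ref{thm:gen} in Section~\ref{sec:gen}.

\section{Preliminaries}\label{sec:pre}
We identify the plane with $\C$, and write $wX\ce\{wx:x\in X\}$. We use $|X|$ for the size of a finite set and for the Lebesgue measure of a subset of $\R^d$. For subsets $X,Y,Z$ of an abelian group, let
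\[
T(X,Y,Z)\ce|\{(a,b)\in X\times Y:-a-b\in Z\}|.
\]
This is symmetric in the three sets and is at most $|X||Y|$. Let $R_d(x,y,z)$ be the value of $T$ for three balls in $\R^d$ with center $0$ and volumes $x,y,z$. The function $R_d$ is symmetric, nondecreasing in each variable, and homogeneous of degree $2$.

\begin{theorem}[Brascamp, Lieb, and Luttinger~\cite{BLL}]\label{thm:BLL}
Let $E_1,\dots,E_m\subseteq\R^d$ have finite measure, and let $p_j,q_j\in\R$. The measure of $\{(a,b)\in(\R^d)^2:p_ja+q_jb\in E_j\text{ for all }j\}$ does not decrease when every $E_j$ is replaced by the ball with center $0$ and volume $|E_j|$. In particular, we have Riesz's inequality $T(X,Y,Z)\le R_d(|X|,|Y|,|Z|)$.
\end{theorem}

We need the following elementary values. First, $R_3(1,1,1)=15/32$. Second,
\begin{equation}\label{eq:R1}
R_1(x,y,z)=\int_0^{\min(x,y)}\min(z,\,x+y-2s)\,ds.
\end{equation}
This equals $(2xy+2yz+2zx-x^2-y^2-z^2)/4$ if $x,y,z$ satisfy the triangle inequalities, and the product of the two smallest variables otherwise. Hence,
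\begin{equation}\label{eq:R1b}
R_1(x,y,z)\le(xy+yz+zx)/4,
\end{equation}
with equality only if $x=y=z$ or two of the variables vanish. Third, $R_2(1,1,u)=\varphi(u)$. We have $\varphi(u)=1$ for $u\ge4$. For $u=2+2\cos\sigma$ with $0<\sigma<\pi$, the formula for the area of the intersection of two equal discs gives
\begin{equation}\label{eq:phi}
\varphi'(u)=\frac{\sigma-\sin\sigma}{\pi},\qquad
\varphi(u)=1+\frac{(u-1)\sigma-(2+\cos\sigma)\sin\sigma}{\pi},\qquad
\varphi''(u)=-\frac{\tan(\sigma/2)}{2\pi}.
\end{equation}
So $\varphi$ is concave, $\varphi'$ is convex, and $\varphi(2)=2\kappa_0$. We write
\[
\kappa\ce\varphi(1)=1-\frac{3\sqrt3}{4\pi}=0.5865\ldots,\qquad
\lambda\ce\varphi(2)-\frac12=2\varphi'(2)=1-\frac2\pi=0.3633\ldots.
\]

\begin{lemma}\label{lem:BM}
Let $L_1,\dots,L_m:\C^2\to\C$ be linear forms with no common nonzero root. For $\mathbf x\in\R_{\ge0}^m$, let $V(\mathbf x)$ be the volume of $\{u\in\C^2:\pi|L_j(u)|^2\le x_j\text{ for all }j\}$. If $V(\mathbf x)=V(\mathbf y)$, then $V(\mathbf x)\le V((\mathbf x+\mathbf y)/2)$.
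\end{lemma}
\begin{proof}
The body for $(\mathbf x+\mathbf y)/2$ contains the Minkowski average of the bodies for $\mathbf x$ and $\mathbf y$. Apply the Brunn--Minkowski inequality.
\end{proof}

A \emph{progression} of \emph{rank} $D$ is a set
\[
P=\{m_1v_1+\dots+m_Dv_D:m_j\in\Z,\ |m_j|\le N_j\}\subseteq\C,
\]
given together with nonzero generators $v_j$ and integers $N_1\ge\dots\ge N_D\ge1$. Let $\vol(P)\ce\prod_j(2N_j+1)$. We call $P$ \emph{$2$-proper} if the sums $\sum_j m_jv_j$ with $|m_j|\le2N_j$ are distinct. Note that $P=-P$ and that $P+P$ is covered by $2^D$ translates of $P$.

\begin{theorem}[Balog, Szemer\'edi, and Gowers, see Chapter 2 in~\cite{TV}]\label{thm:BSG}
For every $\delta>0$, there is $\delta'>0$ such that if $X,Y,Z\subseteq\C$ have size at most $n$ and $T(X,Y,Z)\ge\delta n^2$, then some $X'\subseteq X$ satisfies $|X'|\ge\delta'n$ and $|X'+X'|\le n/\delta'$.
\end{theorem}

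\begin{theorem}[Freiman, see~\cite{Bi} and Chapters 3 and 5 in~\cite{TV}]\label{thm:Fr}
For every $K$, there is $K'$ such that every finite nonempty $B\subseteq\C$ with $|B+B|\le K|B|$ is contained in a translate of a $2$-proper progression of rank at most $K'$ and volume at most $K'|B|$.
\end{theorem}

\begin{theorem}[Motzkin and Straus~\cite{MS}]\label{thm:MS}
If $p$ is a probability vector on the vertices of a $K_4$-free graph, then the sum of $p_gp_h$ over all edges $gh$ is at most $1/3$.
\end{theorem}

In every statement below, the implicit constants in the conclusion depend only on the parameters $c,\delta$ and on the implicit constants in the hypotheses. In particular, they never depend on the coefficients of the equations.

An \emph{$n$-progression} is a progression $P$ with rank $O(1)$, $\vol(P)=O(n)$, and $|P|=\Omega(n)$. A set is \emph{$P$-bounded} if it is covered by $O(1)$ translates of $P$. Unions and sums of $O(1)$ such sets are again $P$-bounded, and if $wP$ is $P$-bounded, then so is $w^2P$. A $P$-bounded set has size $O(n)$ and is covered by $O(n/N_1)$ lines parallel to $v_1$.

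\section{A discrete rearrangement inequality}\label{sec:riesz}
The one-dimensional case is classical, see Chapter~X in~\cite{HLP} and~\cite{Le}. We include a proof of the form that we need.

\begin{lemma}\label{lem:one}
For finite subsets $X,Y,Z$ of a torsion-free abelian group, we have $T(X,Y,Z)\le R_1(|X|,|Y|,|Z|)+1/4$.
\end{lemma}
\begin{proof}
Fix a translation-invariant linear order on the group. Let $X=\{a_1<\dots<a_x\}$, $Y=\{b_1<\dots<b_y\}$, and $z=|Z|$. For $1\le k\le\min(x,y)$, consider the chain
\[
(a_k,b_1),\dots,(a_k,b_{y-k+1}),(a_{k+1},b_{y-k+1}),\dots,(a_x,b_{y-k+1}).
\]
These chains partition $X\times Y$, and the sum of the two entries strictly increases along each of them. Hence, $T(X,Y,Z)\le\sum_k\min(z,x+y+1-2k)$. This is the midpoint sum, with step $1$, for the integral~\eqref{eq:R1}. The integrand is linear except at $s=(x+y-z)/2$, where its slope changes from $0$ to $-2$. So the sum exceeds the integral by $0$ or $1/4$.
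\end{proof}

\begin{proposition}\label{pro:riesz}
Let $X,Y,Z$ be finite subsets of $H_1\oplus\dots\oplus H_d$, where every $H_j$ is a torsion-free abelian group. Let $\ell_j(X)$ be the number of cosets of $H_j$ meeting $X$. Then
\[
T(X,Y,Z)\le R_d(|X|,|Y|,|Z|)+\frac14\sum_{j=1}^d\ell_j(X)\,\ell_j(Y).
\]
\end{proposition}
\begin{proof}
Equip $\R^j\times H_{j+1}\times\dots\times H_d$ with the product of Lebesgue and counting measures. Let $X_0\ce X$. Given $X_{j-1}$, replace each of its fibers in the $j$th coordinate, which is a subset of $H_j$ of some size $k$, by the real interval $(-k/2,k/2)$. This gives a set $X_j\subseteq\R^j\times H_{j+1}\times\dots\times H_d$, which is a finite union of boxes and has measure $|X|$. Define $Y_j$ and $Z_j$ in the same way.

Let $p_j$ be the projection that forgets the $j$th coordinate. Applying Lemma~\ref{lem:one} to every triple of nonempty fibers whose base points add up to zero, we get
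\[
T(X_{j-1},Y_{j-1},Z_{j-1})\le T(X_j,Y_j,Z_j)+\tfrac14|p_jX_{j-1}|\,|p_jY_{j-1}|.
\]
For $k>j$, we have $|p_kX_j|\le|p_kX_{j-1}|$. Indeed, fix all coordinates except the $j$th and the $k$th. The corresponding fiber of $p_kX_{j-1}$ is a union of finite sets, and the fiber of $p_kX_j$ is an interval whose length is the largest of their sizes. Therefore, $|p_jX_{j-1}|\le|p_jX|=\ell_j(X)$, and similarly for $Y$. Sum over $j$, and apply Theorem~\ref{thm:BLL} to $X_d,Y_d,Z_d\subseteq\R^d$.
\end{proof}

Consequently, sets that beat the bound in dimension $d+1$ behave as if their dimension were at most $d$.

\begin{lemma}\label{lem:dim}
Let $d\in\{1,2\}$ and $\delta>0$. Let $P$ be an $n$-progression, and let $X,Y,Z$ be $P$-bounded sets of size at most $n$. If $T(X,Y,Z)\ge R_{d+1}(|X|,|Y|,|Z|)+\delta n^2$, then $X\cup Y\cup Z$ is covered by $O(n^{1-1/d})$ parallel lines.
\end{lemma}
\begin{proof}
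The set $B\ce X\cup Y\cup(-Z)\cup\{0\}$ satisfies $|B|\ge\delta n$ and $|B+B|=O(n)$. By Theorem~\ref{thm:Fr}, it lies in a translate of a $2$-proper $n$-progression $P'$. Let $v_j$, $N_j$, and $D$ refer to $P'$, and let $\chi:B\to\Z^D$ be the coordinate map. For $(a,b,c)\in X\times Y\times Z$, we have $a+b+c=0$ if and only if $\chi(a)+\chi(b)=\chi(-c)+\chi(0)$.

Suppose that $D>d$. Apply Proposition~\ref{pro:riesz} to $\chi(X)$, $\chi(Y)$, and $-\chi(-Z)-\chi(0)$, writing $\Z^D$ as the sum of $d$ copies of $\Z$ and one copy of $\Z^{D-d}$. Every $\ell_j$ is at most $\vol(P')/N_{d+1}$, so $\delta n^2=O(n^2/N_{d+1}^2)$ and $N_{d+1}=O(1)$. Thus, whether or not $D>d$, we have $N_1^d=\Omega(n)$. Hence, $B$ is covered by $O(n/N_1)=O(n^{1-1/d})$ lines parallel to $v_1$, and so is $X\cup Y\cup Z$.
\end{proof}

\section{Structure result}\label{sec:str}
Fix a \emph{system} of one or two equations of the form $\alpha_1x_1+\alpha_2x_2+\alpha_3x_3=0$ with nonzero complex coefficients. A \emph{solution} in $A\subseteq\C$ is one of the equations together with a triple in $A^3$ satisfying it. Let $\sol(A)$ be the number of solutions. We have $\sol(A)\le2|A|^2$, and two distinct points lie together in at most $12$ solutions. A \emph{word} of length $k$ is a product of $k$ ratios $\alpha_j/\alpha_{j'}$, each formed from the coefficients of one equation.

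\begin{definition}
A finite set $A$ with $|A|\ge2$ is a \emph{$c$-expander} if, for every partition $A=X\cup Y$, at least $c|X||Y|$ solutions meet both $X$ and $Y$.
\end{definition}

Expanders arise as follows. Let $c>0$ and $C\ge2$, and let $A$ be a smallest set with $\sol(A)>c|A|^2+C|A|$. Then $|A|>C/2$, and for every partition into nonempty parts,
\begin{equation}\label{eq:min}
\sol(A)-\sol(X)-\sol(Y)>2c|X||Y|.
\end{equation}
So $A$ is a $2c$-expander. We can make $|A|$ as large as we wish by increasing $C$, and this does not affect the expansion constant.

\begin{proposition}\label{pro:cover}
For every $c$-expander $A$ of size $n$, there is an $n$-progression $P$ such that $A$ is covered by $O(1)$ sets of the form $t+gP$, where $t\in\C$ and $g$ is a word of length $O(1)$.
\end{proposition}
\begin{proof}
Every point lies in at least $c(n-1)\ge cn/2$ solutions containing another point, so one of the equations has $\Omega(n^2)$ solutions. By Theorems~\ref{thm:BSG} and~\ref{thm:Fr}, some $X_0\subseteq A$ of size $\Omega(n)$ lies in a translate of an $n$-progression $P$.

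Suppose that a set $X$ with $X_0\subseteq X\subsetneq A$ has a cover of the required form, and let $Y\ce A\sm X$. Call $y\in Y$ \emph{attached} if it lies in at least $c|X|/4$ solutions that meet $X$. No $y\in Y$ lies in more than $12|X|$ such solutions, so by expansion, at least $c|Y|/16$ points are attached. Moreover, if $|Y|\le cn/48$, then every $y\in Y$ is attached, since at most $12|Y|\le cn/4$ solutions contain $y$ and another point of $Y$. Therefore, adding the attached points to $X$ repeatedly exhausts $A$ in $O(1)$ rounds. It remains to cover the points attached in one round.

Let $y$ be attached. By the pigeonhole principle, there are an equation, positions $j\ne k$, and a member $t+gP$ of the cover of $X$, such that $\Omega(n)$ solutions of this equation have $x_j=y$ and $x_k\in t+gP$. Let $Z_y\subseteq A$ be the set of the entries in the remaining position of these solutions, so $|Z_y|=\Omega(n)$. There are $O(1)$ possibilities for the equation, the positions, and the member of the cover. Fix one possibility, and among the corresponding points $y$, take a maximal family with pairwise disjoint sets $Z_y$. This family has size $O(1)$. Every corresponding $y$ satisfies $Z_y\cap Z_{y'}\ne\varnothing$ for some $y'$ in the family. Subtracting the two equations gives
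\[
y\in y'+(\alpha_k/\alpha_j)\,g\,(P-P),
\]
and this set is covered by $O(1)$ translates of $(\alpha_k/\alpha_j)gP$.
\end{proof}

The next lemma says that two pieces of the cover can interact only if their progressions are comparable.

\begin{lemma}\label{lem:comm}
Let $P$ be an $n$-progression, and let $g,g'\in\C\sm\{0\}$. Suppose that $U$ is $gP$-bounded, $U'$ is $g'P$-bounded, and some $s\in\C$ has at least $\delta n$ representations $s=u+u'$ with $u\in U$ and $u'\in U'$. Then $(g'/g)P$ is $P$-bounded.
\end{lemma}
\begin{proof}
Let $w\ce g'/g$. By the pigeonhole principle, $E\ce P\cap(t+wP)$ has size $\Omega(n)$ for some $t$. Take a maximal set $W\subseteq wP$ such that the sets $x+E$, $x\in W$, are disjoint. All of them lie in $t+w(P+P)$, so $|W|=O(1)$. By maximality, $wP\subseteq W+E-E\subseteq W+P+P$.
\end{proof}

\section{Proof of Theorem~\ref{thm:eq}}\label{sec:eq}
Let $\omega\ce e^{2\pi\ii/3}$, and consider the equation $x_1+\omega x_2+\omega^2x_3=0$. Its solutions are the constant triples and the equilateral triangles listed counterclockwise. So $A$ contains exactly $(\sol(A)-|A|)/3$ equilateral triangles, and we need to show that the maximum of $\sol(A)$ over $n$-point sets is $\kappa n^2+O(n)$.

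\begin{proof}[Proof of the upper bound]
Let $C$ be large, let $A$ be a smallest set with $\sol(A)>\kappa|A|^2+C|A|$, and let $n\ce|A|$. By~\eqref{eq:min} and Proposition~\ref{pro:cover}, there are an $n$-progression $P$ and a partition $A=A_0\cup A_1\cup A_2$ such that $A_j$ is $\omega^jP$-bounded. None of the implicit constants depends on $C$.

A solution in $A_{j_1}\times A_{j_2}\times A_{j_3}$ has \emph{type} $(j_1,j_2,j_3)$. Call the type \emph{aligned} if $j_1\equiv j_2+1\equiv j_3+2\pmod3$. There are three aligned types. Each uses all three parts, so it has at most $(n/3)^2$ solutions. Since $\kappa>1/3$, some type that is not aligned has $\Omega(n^2)$ solutions. Two of the sets $A_{j_1}$, $\omega A_{j_2}$, $\omega^2A_{j_3}$ are then bounded by different rotations of $P$. Fixing the most popular value of the remaining variable and applying Lemma~\ref{lem:comm}, we get that $\omega P$ or $\omega^2P$ is $P$-bounded. By squaring, both are.

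Hence, $B\ce A\cup\omega A\cup\omega^2A$ is $P$-bounded. We have
\[
T(A,\omega A,\omega^2A)=\sol(A)>\kappa n^2>R_3(n,n,n)+n^2/10.
\]
By Lemma~\ref{lem:dim} with $d=2$, the set $B$ is covered by $O(\sqrt n)$ lines parallel to some $v\ne0$. Since $B=\omega B$, it is also covered by $O(\sqrt n)$ lines parallel to $\omega v$. Proposition~\ref{pro:riesz}, applied to $\C=\R v\oplus\R\omega v$, gives $\sol(A)\le\kappa n^2+O(n)$. This is a contradiction when $C$ is large enough.
\end{proof}

For the lower bound, we improve the error term for the lattice disc by averaging over its center.

\begin{proof}[Proof of the lower bound]
Let $\Lambda$ be a triangular lattice of covolume $1$, and let $D$ be a disc of area $n$ and radius $r$. Choose $t$ uniformly from $\C/\Lambda$, and let $A_t\ce(\Lambda+t)\cap D$. The solutions are the triples $(a,a+v,a-\omega^2v)$, so
\[
\mathbb E\sol(A_t)=\sum_{v\in\Lambda}g(v),\quad\text{where}\quad g(v)\ce|D\cap(D-v)\cap(D+\omega^2v)|.
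\]
We have $\int g=R_2(n,n,n)=\kappa n^2$. By elementary geometry, $g(v)=r^2\gamma(|v|/r)$, where $\gamma(s)=0$ for $s\ge\sqrt3$ and $\gamma'(s)=\sqrt3s/2-3\sqrt{1-s^2/4}$ for $0\le s\le\sqrt3$. So $\gamma'$ is Lipschitz on $[0,\infty)$. Thus, $g$ is $O(r)$-Lipschitz, and on the Voronoi cell of $v\in\Lambda\sm\{0\}$, its gradient is $O(r/|v|)$-Lipschitz. The cells are centrally symmetric, so
\[
\Big|\sum_{v\in\Lambda}g(v)-\int g\Big|=O(r)+\sum_{v\in\Lambda,\ 0<|v|\le O(r)}O(r/|v|)=O(n).
\]

We have $\mathbb E|A_t|=n$ and $|A_t|=n+O(r)$. Obtain a set $A'_t$ of size exactly $n$ by adding or deleting, one at a time, points of $\Lambda+t$ within distance $O(1)$ of the boundary of $D$. Each step changes the number of solutions by $3\mu n+O(r)$. Here $\mu n$ is the area of the intersection of $D$ with its rotation by $\pi/3$ about a boundary point, so $\mu$ is an absolute constant. Hence,
\[
\sol(A'_t)=\sol(A_t)+3\mu n\,(n-|A_t|)+O(n).
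\]
Taking expectations, we get $\mathbb E\sol(A'_t)=\kappa n^2+O(n)$.
\end{proof}

\section{Squares and isosceles right triangles}\label{sec:gauss}
In this section, the system consists of the equation
\begin{equation}\label{eq:ir}
(1-\ii)x_1+\ii x_2-x_3=0.
\end{equation}
Its nonconstant solutions correspond bijectively to the isosceles right triangles, with the right angle at $x_1$. Let $\eta\ce1+\ii$.

\begin{lemma}\label{lem:gauss}
Let $A$ be a $c$-expander of size $n$ with $\sol(A)\ge0.3n^2$. There are $v\ne0$ and $N=\Omega(n^{c'})$, where $c'>0$ depends only on $c$, with the following properties.
\begin{enumerate}
\item Each of $A$, $\ii A$, and $(1-\ii)A$ is covered by $O(n/N)$ lines parallel to $v$, and also by $O(n/N)$ lines parallel to $\ii v$.
\item The set $A+\{(p+q\ii)v:p,q\in\Z,\ |p|,|q|\le N\}$ has size $O(n)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $P$ be given by Proposition~\ref{pro:cover}. We have $\ii=\eta^2/2$, $1-\ii=-\eta^3/2$, and $\eta^4=-4$. The dilates $2P$ and $\frac12P$ are $P$-bounded. So there is a partition $A=A_0\cup\dots\cup A_3$ such that $A_j$ is $\eta^jP$-bounded, and the exponent of $\eta$ matters only modulo $4$.

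Call a type $(j_1,j_2,j_3)$ aligned if $j_1+3\equiv j_2+2\equiv j_3\pmod4$. The aligned types have at most $\sum_{j\in\Z_4}|A_j||A_{j+1}|\le n^2/4$ solutions in total. So another type has $\Omega(n^2)$ solutions, and Lemma~\ref{lem:comm} shows that $\eta^sP$ is $P$-bounded for some $s\in\{1,2,3\}$. Squaring if $s$ is odd, we get that $\ii P$ is $P$-bounded, and then so is $\eta P\subseteq P+\ii P$. Therefore, all the sets $\eta^jA$, $0\le j\le3$, and $A+P+\ii P$ are $P$-bounded. Take $v\ce v_1$ and $N\ce N_1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sq}}
For $(a,b)\in\C^2$, let $c\ce b+\ii(b-a)$ and $d\ce a+\ii(b-a)$, so that $abcd$ is a possibly degenerate square. The change of coordinates $(a,b)\mapsto(b,c)$ is given by a matrix over $\Z[\ii]$ whose determinant is a unit. The same is therefore true for $(c,d)$ and $(d,a)$. Let
\[
\sq(E_1,E_2,E_3,E_4)\ce|\{(a,b):a\in E_1,\ b\in E_2,\ c\in E_3,\ d\in E_4\}|,
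\]
which is invariant under cyclic shifts of the sets. A finite set $A$ contains exactly $(\sq(A)-|A|)/4$ squares, where $\sq(A)\ce\sq(A,A,A,A)$.

\begin{lemma}\label{lem:sq}
For measurable sets $E_j\subseteq\C$ of finite area, we have
\[
\sq(E_1,E_2,E_3,E_4)\le\frac\lambda4(|E_1|+|E_3|)(|E_2|+|E_4|),
\]
with equality when all four sets are the same disc.
\end{lemma}
\begin{proof}
Let $c'\ce\ii c$. Then $b=\frac{1+\ii}2(a-c')$ and $d=\frac{1-\ii}2(a+c')$. So the four conditions say that $a$, $c'$, $a-c'$, and $a+c'$ lie in rotated and scaled copies of the sets $E_j$. By Theorem~\ref{thm:BLL}, we may assume that all $E_j$ are discs with center $0$. By Lemma~\ref{lem:BM} and the cyclic symmetry, we may further assume that $|E_1|=|E_3|=x$ and $|E_2|=|E_4|=y$, where $x\ge y>0$.

Use $(b,d)$ as coordinates, which introduces a Jacobian factor $1/2$. We have $a=(d-\ii b)/(1-\ii)$ and $c=(b-\ii d)/(1-\ii)$. Each of the conditions $a\in E_1$ and $c\in E_3$ holds on a $\varphi(2x/y)$ fraction of $E_2\times E_4$. Since $|a|^2+|c|^2=|b|^2+|d|^2$ and $x\ge y$, at least one of them always holds. Therefore,
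\[
\sq(E_1,E_2,E_3,E_4)=y^2\Big(\varphi\Big(\frac{2x}y\Big)-\frac12\Big)
\le y^2\Big(\lambda+\frac\lambda2\Big(\frac{2x}y-2\Big)\Big)=\lambda xy,
\]
where we bound the concave function $\varphi$ by its tangent at $2$. Equality holds for $x=y$.
\end{proof}

By the equality case, a disc in $\Z[\ii]$ gives the lower bound in Theorem~\ref{thm:sq}. For the upper bound, fix $\eps>0$, let $C$ be large in terms of $\eps$, and let $A$ be a smallest set with $\sq(A)>(\lambda+\eps)|A|^2+C|A|$. Then $n\ce|A|>C$. As in~\eqref{eq:min}, every partition $A=X\cup Y$ is crossed by at least $2\lambda|X||Y|$ of the quadruples counted by $\sq(A)$. Each of them contains a solution of~\eqref{eq:ir} that meets both parts, and a solution lies in at most four quadruples. So $A$ is a $\lambda/2$-expander. Also, $\sol(A)\ge\sq(A)>0.3n^2$. Thus, Lemma~\ref{lem:gauss} applies with absolute constants, and after a similarity we may assume that $v=1$.

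Fix integers $k$ and $J$ that are large in terms of $\eps$. Since $n$ is large, we may assume that $k^J\le N$. For $0\le j\le J$, tile every coset of $\Z[\ii]$ in $\C$ by $k^j\times k^j$ square blocks of points, called \emph{$k^j$-cells}, so that each tiling refines the next one. Let $f_j(x)$ be the density of $A$ in the $k^j$-cell containing $x$. The differences $f_j-f_{j+1}$ are pairwise orthogonal and $\|f_0\|_2^2=n$, so $\|f_j-f_{j+1}\|_2^2\le n/J$ for some $j<J$. Fix this $j$, and let $m\ce k^j$, $M\ce km$, and $f\ce f_{j+1}$. By the second part of Lemma~\ref{lem:gauss}, only $O(n/M^2)$ of the $M$-cells meet $A$. So the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:L1}
\|f_j-f\|_1=O(n/\sqrt J).
\end{equation}

Every $M$-cell $K$ is the intersection of its coset with a half-open square $\widehat K$ of side $M$, and we choose these squares to tile the plane for each coset. For a coset $\gamma$, let $F_\gamma:\C\to[0,1]$ take the value $f(K)$ on $\widehat K$, for every $M$-cell $K\subseteq\gamma$. Then $\int F_\gamma=n_\gamma\ce|A\cap\gamma|$. For cosets $\gamma_1\ni a$ and $\gamma_2\ni b$, let $\gamma_3$ and $\gamma_4$ be the cosets containing $c$ and $d$. They depend only on $\gamma_1$ and $\gamma_2$.

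\begin{claim}\label{cla:cont}
We have
\[
\sq(A)\le\sum_{\gamma_1,\gamma_2}\iint\min\big(F_{\gamma_1}(a),F_{\gamma_3}(c)\big)\min\big(F_{\gamma_2}(b),F_{\gamma_4}(d)\big)\,da\,db+O\Big(\frac1k+\frac1{\sqrt J}\Big)n^2.
\]
\end{claim}
\begin{proof}
For $M$-cells $K_1,\dots,K_4$ that meet $A$, let $\Omega$ be the set of the quadruples $(a,b,c,d)\in K_1\times\dots\times K_4$ that form a square as above. Given $K_1$ and $K_2$, there are $O(1)$ choices of $K_3$ and $K_4$ with $\Omega\ne\varnothing$. So there are $O(n^2/M^4)$ nonempty sets $\Omega$. Fix one, and let $\widehat\Omega$ be defined in the same way from the squares $\widehat K_1,\dots,\widehat K_4$. Take any two consecutive vertices, say $(b,c)$, as coordinates. Then $\widehat\Omega$ is a convex subset of $\R^4$ with diameter $O(M)$, and $\Omega$ is its intersection with a translate of $\Z^4$. In particular, $|\Omega|=|\widehat\Omega|+O(M^3)$.

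The boundary of $\widehat\Omega$ cuts $O(k^3)$ products of two $m$-cells, and these contain $O(M^4/k)$ pairs in total. On a full product of two $m$-cells, the functions $1_A(b)1_A(c)$ and $f_j(b)f_j(c)$ have the same sum. Hence, the number of members of $\Omega$ lying in $A^4$ is at most
\[
\sum_\Omega1_A(b)1_A(c)\le|\widehat\Omega|f(K_2)f(K_3)+\sum_\Omega|f_j(b)f_j(c)-f(b)f(c)|+O(M^4/k).
\]
For each $\Omega$, use the pair of consecutive vertices for which the first term is smallest. That term then equals $|\widehat\Omega|\min(f(K_1),f(K_3))\min(f(K_2),f(K_4))$. Now sum over $\Omega$. For each of the four choices of a pair, the middle terms add up to at most $2n\|f_j-f\|_1$, so the claim follows from~\eqref{eq:L1}.
\end{proof}

Write the two minima in Claim~\ref{cla:cont} as integrals over levels $s$ and $t$. By Lemma~\ref{lem:sq}, the term for $(\gamma_1,\gamma_2)$ is
\[
\int_0^1\!\!\int_0^1\sq\big(\{F_{\gamma_1}>s\},\{F_{\gamma_2}>t\},\{F_{\gamma_3}>s\},\{F_{\gamma_4}>t\}\big)\,ds\,dt
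\le\frac\lambda4(n_{\gamma_1}+n_{\gamma_3})(n_{\gamma_2}+n_{\gamma_4}).
\]
Each of $(\gamma_1,\gamma_2)$, $(\gamma_2,\gamma_3)$, $(\gamma_3,\gamma_4)$, and $(\gamma_4,\gamma_1)$ runs through all pairs of cosets exactly once. So these bounds add up to $\lambda n^2$, and $\sq(A)\le(\lambda+\eps)n^2$ by the choice of $k$ and $J$. This contradiction proves Theorem~\ref{thm:sq}.\qed

\subsection{Proof of Theorem~\ref{thm:ir}}
The following is the construction from~\cite{AFR}.

\begin{construction}\label{con:two}
Take two discs with center $0$ and areas $x$ and $y$, where $x+y=n$. Let $X$ consist of the points of $\Z[\ii]$ in the first disc, and let $Y$ consist of the points of $\Z[\ii]+\eta/2$ in the second.
\end{construction}

For $x_2,x_3\in X$, the point $x_1=(x_3-\ii x_2)/(1-\ii)$ lies in $\Z[\ii]$ if $\eta$ divides $x_2-x_3$, and in $\Z[\ii]+\eta/2$ otherwise. These pairs give $\frac{x^2}2\varphi(2)+\frac{x^2}2\varphi(2y/x)+o(n^2)$ triangles in $X\cup Y$. The same count applies to $x_2,x_3\in Y$, with $x$ and $y$ exchanged. The total is $G(x,y)+o(n^2)$, which proves the lower bound. For the upper bound, we start with two estimates on $G$.

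\begin{lemma}\label{lem:G}
If $x/4\le y\le x$, then $G(x,y)\le\kappa_0(x+y)^2$. Moreover, $\kappa_0\le\kappa_1\le\kappa_0+0.007$.
\end{lemma}
\begin{proof}
Assume that $0<y\le x$. Let $t\ce y/x$ and $\psi(t)\ce\varphi(2t)/t$. Then
\begin{equation}\label{eq:psi}
G(x,y)-\kappa_0(x+y)^2=\frac{xy}2\big(\psi(t)+\psi(1/t)-2\psi(1)\big),
\end{equation}
where $2\psi(1)=3-4/\pi>1.726$.

By~\eqref{eq:phi}, the second derivative of $\varphi(u)/u$ with respect to $\log u$ is
\[
u\varphi''(u)-\varphi'(u)+\frac{\varphi(u)}u=-\frac{k(\sigma)}{\pi u},\quad\text{where}\quad k(\sigma)\ce(2+\cos\sigma)\sin\sigma+\sigma-\pi.
\]
We have $k'(\sigma)=2\cos\sigma(1+\cos\sigma)$, and $k$ is positive at $\pi/3$ and $2\pi/3$. So $k$ is positive on $[\pi/3,2\pi/3]$, which corresponds to $1\le u\le3$. Hence, $\psi$ is a concave function of $\log t$ for $1/2\le t\le3/2$, and~\eqref{eq:psi} is nonpositive for $2/3\le t\le1$.

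For smaller $t$, we use $\psi(1/t)\le t$. The function $\psi(t)+t=2\int_0^1\varphi'(2ts)\,ds+t$ is convex and tends to $2$ as $t\to0$. From~\eqref{eq:phi}, we have
\begin{equation}\label{eq:num}
\varphi(1/2)=0.3518\ldots\quad\text{and}\quad\varphi(4/3)=0.7025\ldots.
\end{equation}
So $\psi(t)+t$ is less than $1.66$ at $t=1/4$ and less than $1.721$ at $t=2/3$. By convexity,~\eqref{eq:psi} is negative for $1/4\le t\le2/3$. For $t\le1/4$, convexity gives $\psi(t)+t\le2-1.36t$, so~\eqref{eq:psi} is at most $x^2t(0.274-1.36t)/2\le0.007x^2$. Finally, $G(1,0)=\kappa_0$.
\end{proof}

Fix $\eps>0$, let $C$ be large in terms of $\eps$, and let $A$ be a smallest set with $\sol(A)>(\kappa_1+\eps)|A|^2+C|A|$. Let $n\ce|A|$. By~\eqref{eq:min}, Lemma~\ref{lem:gauss} applies with absolute constants. Let $L=O(n/N)$ bound the numbers of lines in its first part.

The $\Z[\ii]$-module generated by $A$ is free of finite rank, so it has a $\Z[\ii]$-linear map $\xi$ to $\Z[\ii]$ that is injective on $A$. A \emph{class of level $j$} is the possibly empty set of the points $a\in A$ for which $\xi(a)$ has a given residue modulo $\eta^j$. Every class splits into two \emph{children} of the next level, and every class of large level has at most one point. Consider a class $S$ with children $X,Y$, whose children are $X_0,X_1$ and $Y_0,Y_1$. We denote sizes by the corresponding lowercase letters. Define $\val(S)\ce0$ if $s\le1$, and otherwise
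\[
\val(S)\ce\val(X)+\val(Y)+2R_2(y,x_0,x_1)+2R_2(x,y_0,y_1).
\]

\begin{claim}\label{cla:tree}
We have $\sol(A)\le\val(A)+4Ln+n$.
\end{claim}
\begin{proof}
Consider a solution $(a,b,d)$ of~\eqref{eq:ir} that lies in a class $S$ of level $j$, but not in a child of $S$. We have $d-a=\ii(b-a)$ and $d-b=\ii\eta(b-a)$. So the largest power of $\eta$ dividing $\xi(b-a)$ or $\xi(d-a)$ is $\eta^j$, and the largest one dividing $\xi(d-b)$ is $\eta^{j+1}$. Thus, $a$ lies in one child of $S$, while $b$ and $d$ lie in different children of the other child.

The number of such solutions is a sum of four terms like $T((1-\ii)X,\ii Y_0,-Y_1)$. By Proposition~\ref{pro:riesz}, applied to $\C=\R v\oplus\R\ii v$, it is at most
\[
2R_2(y,x_0,x_1)+2R_2(x,y_0,y_1)+2\min(x,L)\min(y,L).
\]
Let $\theta(s)\ce\int_0^s\min(p,2L)\,dp$. Then $\theta(x+y)-\theta(x)-\theta(y)$ is the area of the part of $[0,x]\times[0,y]$ where the sum of the coordinates is at most $2L$. This area is at least $\min(x,L)\min(y,L)$. Hence, summed over all classes, the error terms telescope to at most $2\theta(n)\le4Ln$. There are also $n$ constant solutions.
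\end{proof}

\begin{claim}\label{cla:val}
Every class $S$ satisfies $\val(S)\le\kappa_1s^2$. If both children of $S$ have size at least $s/5$, then $\val(S)\le\kappa_0s^2$.
\end{claim}
\begin{proof}
We use downward induction on the level. If a child of $S$ is empty, then the claim follows from the claim for the other child. So assume that $x,y>0$. Let $h(X)\ce\val(X)+2R_2(y,x_0,x_1)$, and define $h(Y)$ symmetrically, so that $\val(S)=h(X)+h(Y)$. If $x_0,x_1\ge x/5$, then by induction and Lemma~\ref{lem:BM},
\begin{equation}\label{eq:h1}
h(X)\le\kappa_0x^2+2R_2(y,x/2,x/2)=\kappa_0x^2+\frac{x^2}2\varphi\Big(\frac{2y}x\Big).
\end{equation}
Otherwise, bounding $R_2$ by a product of two of its arguments, we get
\begin{equation}\label{eq:h2}
h(X)\le\kappa_1x^2+\min\Big(\frac{2xy}5,\frac{8x^2}{25}\Big).
\end{equation}
For $t\ge1/4$, we have $0.007+\min(2t/5,8/25)\le\varphi(2t)/2$. Indeed, since $\varphi$ is concave and nondecreasing, it is enough to check this at $t=1/4$ and $t=4/5$, where it follows from~\eqref{eq:num}. So by Lemma~\ref{lem:G}, inequality~\eqref{eq:h1} holds in both cases whenever $y\ge x/4$.

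Assume without loss of generality that $x\ge y$. Then the analogue of~\eqref{eq:h1} holds for $Y$. If~\eqref{eq:h1} also holds for $X$, then $\val(S)\le G(x,y)$, and both statements follow from~\eqref{eq:G} and Lemma~\ref{lem:G}. Otherwise, $y<x/4$, so only the first statement is needed. By~\eqref{eq:h2},
\[
\val(S)\le\kappa_1x^2+\frac{2xy}5+\kappa_0y^2+\frac{y^2}2\le\kappa_1(x+y)^2,
\]
where we use $2/5+1/8<2\kappa_1$.
\end{proof}

By Claims~\ref{cla:tree} and~\ref{cla:val}, we have $\sol(A)\le\kappa_1n^2+O(n^2/N)+n$. Since $n>C/2$ is large, this is a contradiction, and Theorem~\ref{thm:ir} follows.\qed

\section{Maximum number of copies of a typical triangle}\label{sec:gen}
We first show that only finitely many dilations can nearly preserve a large progression. For transcendental dilations, see also Konyagin and {\L}aba~\cite{KL}.

\begin{lemma}\label{lem:alg}
For every integer $M\ge1$, there are $n_0$ and a finite set $E_M\subseteq\C$ with the following property. If $P$ is a progression of rank at most $M$ with $|P|\ge n_0$, and $wP$ is covered by $M$ translates of $P$, then $w\in E_M$.
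\end{lemma}
\begin{proof}
If $N_s<M\prod_{j>s}(2N_j+1)$ for every $s$, then $|P|$ is bounded in terms of $M$. So we can fix an $s$ for which this fails. Let $V$ be the rational span of $v_1,\dots,v_s$. The set $wP$ is covered by at most $N_s$ cosets of $V$. For $j\le s$, two of the points $kwv_j$, $0\le k\le N_s$, lie in the same coset, so $wv_j\in V$. Thus, $wV\subseteq V$, and $w$ is algebraic of degree at most $M$.

Let $h\ce M2^M$. By induction on $k$, the set $P+wP+\dots+w^kP$ is covered by $h^k$ translates of $P$. As $|P|$ is large, we have $N_1\ge h$. So this set contains all the sums $\sum_{j=0}^km_jw^jv_1$ with integers $0\le m_j\le h$. For large $k$, we have $(h+1)^{k+1}>h^k|P|$, and two of the sums coincide. Hence, $w$ is a root of a nonzero integer polynomial with coefficients in $[-h,h]$. Therefore, the minimal polynomial of $w$ over $\Z$ has leading coefficient at most $h$, roots of modulus at most $h+1$, and degree at most $M$. There are finitely many such polynomials.
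\end{proof}

We prove both parts of Theorem~\ref{thm:gen} together. When only one orientation is counted, the system is $(z-1)x_1-zx_2+x_3=0$. Otherwise, we add the same equation with $\bar z$ in place of $z$. Every copy of $\tri_z$ gives a solution, and a nonconstant solution consists of three distinct points. By Construction~\ref{con:lines}, it is enough to prove that $\sol(A)\le|A|^2/12+C|A|$ for all $A$, unless $z$ is exceptional.

We regard words formally. Let $\Gamma$ be the free abelian group, written multiplicatively, on the symbols $z,z-1,\bar z,\overline{z-1}$, or on the first two of them if there is one equation. Every coefficient and every word defines an element of $\Gamma$, whose value is the corresponding complex number up to sign. Signs are irrelevant, since $P=-P$.

A \emph{type} is an equation, with coefficients $\alpha_1,\alpha_2,\alpha_3$, together with $g_1,g_2,g_3\in\Gamma$. It is \emph{aligned} if $\alpha_1g_1=\alpha_2g_2=\alpha_3g_3$ in $\Gamma$, and then we call $\{g_1,g_2,g_3\}$ an \emph{aligned triple}. Let $\mathcal G$ be the graph on $\Gamma$ whose edges are the pairs inside aligned triples. It is a triangular lattice, or the Cartesian product of two triangular lattices. So every neighborhood induces one or two disjoint $6$-cycles, and $\mathcal G$ is $K_4$-free. Also, every edge determines its aligned type, including the equation and the positions of its two ends.

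\begin{lemma}\label{lem:turan}
For a finitely supported probability vector $p$ on $\Gamma$, let $\Phi(p)$ be the sum of $R_1(p_{g_1},p_{g_2},p_{g_3})$ over all aligned triples. Then $\Phi(p)\le1/12$, with equality only if $p$ is uniform on an aligned triple.
\end{lemma}
\begin{proof}
The inequality follows from~\eqref{eq:R1b} and Theorem~\ref{thm:MS}. Suppose that equality holds. Then every aligned triple with two positive weights has three equal weights. So the support of $p$ contains an aligned triple $\tau=\{g,g',g''\}$ with equal weights. Also, $p$ maximizes the sum in Theorem~\ref{thm:MS}, so the neighborhood of every vertex in the support has weight $2/3$. No vertex has three neighbors in $\tau$. Summing over the vertices of $\tau$, we see that every vertex in the support has exactly two neighbors in $\tau$.

Suppose that the support contains some $h\notin\tau$, adjacent to $g$ and $g'$. Let $\{g,h,k\}$ be the aligned triple containing $gh$. Then $k$ is in the support, and $g''g'hk$ is a path in the neighborhood of $g$. Since this neighborhood induces disjoint $6$-cycles, $k$ is adjacent to neither $g'$ nor $g''$, a contradiction.
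\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gen}]
We choose a small absolute constant $\delta$, then the exceptional set, and then a large absolute constant $C$. Let $A$ be a smallest set with $\sol(A)>|A|^2/12+C|A|$, and let $n\ce|A|$. By~\eqref{eq:min}, $A$ is a $1/6$-expander. By Proposition~\ref{pro:cover}, there are an $n$-progression $P$ and a partition $A=\bigcup_{g\in W}A_g$ such that $A_g$ is $gP$-bounded. Here $W\subseteq\Gamma$ is a fixed finite set. Neither $W$ nor the implicit constants depend on $z$, $\delta$, or $C$.

Consider an equation, positions $j\ne k$, and $g,h\in W$ with $\alpha_jg\ne\alpha_kh$ in $\Gamma$. We claim that, unless $z$ is exceptional,
\begin{equation}\label{eq:few}
|\{(a,b)\in A_g\times A_h:\alpha_ja+\alpha_kb=s\}|\le\delta n\quad\text{for every }s\in\C.
\end{equation}
If~\eqref{eq:few} fails, then by Lemmas~\ref{lem:comm} and~\ref{lem:alg}, the value of the nontrivial element $\alpha_kh/(\alpha_jg)\in\Gamma$ lies in a finite set that depends only on $\delta$. So $z$ satisfies one of finitely many equations
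\[
z^{e_1}(z-1)^{e_2}\bar z^{\,e_3}(\bar z-1)^{e_4}=w,\qquad(e_1,e_2,e_3,e_4)\ne0.
\]
We call these $z$ exceptional. With two equations in the system, we also call $z$ exceptional if $\tri_z$ is isosceles, and then all exceptional $z$ lie in the zero set of one nonzero polynomial in $\mathrm{Re}\,z$ and $\mathrm{Im}\,z$. With one equation, we have $e_3=e_4=0$, and we add only the two $z$ for which $\tri_z$ is equilateral. In this case, the exceptional set is finite. From now on, assume that $z$ is not exceptional.

\begin{claim}\label{cla:three}
For one of the equations, there is a partition $A=B_1\cup B_2\cup B_3$ such that $\alpha_1B_1\cup\alpha_2B_2\cup\alpha_3B_3$ is covered by $O(1)$ parallel lines.
\end{claim}
\begin{proof}
By~\eqref{eq:few}, there are $O(\delta n^2)$ solutions whose type is not aligned. Let $p_g\ce|A_g|/n$. By Lemma~\ref{lem:one}, there are at most $\Phi(p)n^2+O(1)$ solutions of aligned types. So $\Phi(p)\ge1/12-O(\delta)$. Since $\delta$ is small, Lemma~\ref{lem:turan} and compactness give an aligned type $(g_1,g_2,g_3)$ such that each set $B_j\ce A_{g_j}$ has size at most $(1/3+10^{-3})n$, and $Y\ce A\sm(B_1\cup B_2\cup B_3)$ has size at most $10^{-3}n$. Let $\alpha_1,\alpha_2,\alpha_3$ be the coefficients of its equation.

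At most $6n|Y|$ solutions meet $Y$, and every other aligned solution has this type. Therefore,
\[
T(\alpha_1B_1,\alpha_2B_2,\alpha_3B_3)\ge0.076n^2,\quad\text{while}\quad R_2(|B_1|,|B_2|,|B_3|)\le\kappa(1/3+10^{-3})^2n^2\le0.066n^2.
\]
The three sets $\alpha_jB_j$ are $\alpha_1g_1P$-bounded. By Lemma~\ref{lem:dim} with $d=1$, they are covered by $O(1)$ lines parallel to some $v$.

Every $y\in Y$ lies in at least $(n-1)/6$ nonconstant solutions. At most $12|Y|$ of them contain another point of $Y$. In at most $O(\delta n)$ of them, the other two points fall under~\eqref{eq:few}. Hence, some solution through $y$ is of neither kind. Since an edge of $\mathcal G$ determines its aligned type, this is a solution of the chosen equation with $x_j=y$, $x_k\in B_k$, and $x_l\in B_l$, where $\{j,k,l\}=\{1,2,3\}$. So $\alpha_jy$ lies in $-\alpha_kB_k-\alpha_lB_l$, which is covered by $O(1)$ lines parallel to $v$. After finding such a $j$ for every $y\in Y$, add each $y$ to its set $B_j$.
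\end{proof}

Consider an equation of the system, with coefficients $\beta_1,\beta_2,\beta_3$, and a map $\sigma:\{1,2,3\}\to\{1,2,3\}$. We count the solutions of this equation with $x_j\in B_{\sigma(j)}$ for all $j$. The set $\beta_jB_{\sigma(j)}$ is covered by $O(1)$ lines in the direction $v\beta_j/\alpha_{\sigma(j)}$. If two of these three directions differ, then every value of the remaining variable extends to $O(1)$ solutions, and there are $O(n)$ solutions in total.

Suppose that the three directions agree. The arguments of $\alpha_1,\alpha_2,\alpha_3$ are three points of the circle $\R/\pi\Z$, and the arcs between them are the angles of $\tri_z$. Our assumption means that $\sigma$ is induced by a rotation of this circle, if $\beta_j=\alpha_j$ for all $j$, or by a reflection, if $\beta_j=\bar\alpha_j$ for all $j$. A nontrivial rotation would make $\tri_z$ equilateral, and a reflection would make it isosceles. So the equation is the one from Claim~\ref{cla:three}, and $\sigma$ is the identity. By Lemma~\ref{lem:one} and~\eqref{eq:R1b},
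\[
\sol(A)\le R_1(|B_1|,|B_2|,|B_3|)+O(n)\le\frac{n^2}{12}+O(n).
\]
The implicit constant is absolute, so this is a contradiction when $C$ is large enough.
\end{proof}

\section{Concluding remarks}
Because we use Freiman's theorem, the constants in our error terms are very large. For the same reason, the proof does not give a usable list of the exceptional triangles in Theorem~\ref{thm:gen}. Theorems~\ref{thm:eq} and~\ref{thm:ir} show that exceptions do exist.

\begin{problem}
For which triangles $\tri$ is $\limsup_{n\to\infty}S(n,\tri)/n^2$ larger than $1/12$? Does $S(n,\tri)/n^2$ converge for all of them?
\end{problem}

We have not described the extremal point sets. It is natural to expect that, for large $n$, every set with $S(n,\tri_{eq})$ equilateral triangles differs in $o(n)$ points from a disc in a triangular lattice. Proving this by our method would require stability versions of Lemma~\ref{lem:one} and Theorem~\ref{thm:BLL} to be carried through the proof of Proposition~\ref{pro:riesz}.

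\end{document}
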